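\documentclass[12pt, oneside, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Mt}{\widetilde M}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\let\Re\undefined
\DeclareMathOperator{\Re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\begin{abstract}
We prove that the Margulis function can be prescribed, near a constant, in every conformal class close to that of a negatively curved locally symmetric metric. In each dimension $n\geqslant 3$ this gives metrics which have constant Margulis function and are not locally symmetric, disproving a conjecture of Yue.
\end{abstract}

\title{Poincar\'e series and metrics with constant Margulis function}
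\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$ and negative curvature, and let $h$ be the topological entropy of its geodesic flow. Margulis \cite{Mar} proved that the spheres of the universal cover $\Mt$ satisfy
\begin{equation}\label{eq:margulis}
\vol S(x,R)\sim c_g(x)\,e^{hR},\qquad R\to\infty,
\end{equation}
for a positive function $c_g$ on $M$, now called the \emph{Margulis function}. It is constant when $g$ is locally symmetric. Yue \cite{Yue} showed that $c_g$ is smooth, and that on a surface it is constant only if the curvature is constant; see also Knieper \cite{Kni}. He conjectured that in every dimension
\begin{equation}\label{eq:yue}
c_g \text{ is constant}\quad\Longleftrightarrow\quad g \text{ is locally symmetric.}
\end{equation}
Wu \cite{Wu} gives a recent account of the problem and extends the result on surfaces to rank one metrics without focal points. To our knowledge, \eqref{eq:yue} was undecided in every dimension $n\geqslant3$.

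The Margulis function is a residue. With $\Gamma=\pi_1(M)$, it is obtained by integrating in $y$ the residue at $s=h$ of the Poincar\'e series
\[
\eta_g(s;x,y)=\sum_{\gamma\in\Gamma}e^{-s\,d(x,\gamma y)}.
\]
Dang and Rivi\`ere \cite{DR} continued this series meromorphically by means of the resolvent of the geodesic flow. Chaubet and Guedes Bonthonneau \cite{CGB} isolated the general principle: a series counting orbit segments is a pairing of the resolvent with a current, so its residues are pairings of spectral projectors with that current. Both papers apply it at $s=0$, where it produces topological invariants. Here we apply it at $s=h$, in order to differentiate the residue with respect to the metric.

The derivative in conformal directions turns out to be an injective elliptic operator. This suggests that prescribing $c_g$ is a solvable scalar equation for a conformal factor, and our main result confirms it.

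\begin{theorem}\label{thm:main}
Let $(M,g_0)$ be a closed connected locally symmetric manifold of negative curvature and dimension $n\geqslant2$. There are an integer $K$ and $\varepsilon_*>0$ with the following property. If a smooth metric $g_1$ and a smooth function $\psi$ satisfy
\[
\|g_1-g_0\|_{C^K}+\|\psi-1\|_{C^K}<\varepsilon_*,
\]
then there is a smooth negatively curved metric $g$, conformal to $g_1$, such that $c_g$ is a constant multiple of $\psi$. One can choose $g$ so that $g\to g_0$ in $C^\infty$ when $(g_1,\psi)\to(g_0,1)$ in $C^\infty$.
\end{theorem}

Since $c_{\lambda^2g}=\lambda^{n-1}c_g$, a rescaling gives $c_g=\psi$ exactly. For $n=2$ and $\psi=1$, Yue's theorem shows that $g$ is a constant curvature metric in the conformal class of $g_1$. In higher dimension most conformal classes contain no locally symmetric metric, and we obtain the following.

\begin{corollary}\label{cor:yue}
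If $n\geqslant3$, then $g_0$ is a $C^\infty$ limit of negatively curved metrics which have constant Margulis function and are not locally symmetric. In particular \eqref{eq:yue} fails in every dimension $n\geqslant3$.
\end{corollary}

For these metrics the number of geodesic arcs of length at most $R$ from $x$ to $y$ is asymptotic to $Ce^{hR}$, with $C$ independent of $x$ and $y$, as in a locally symmetric space. Theorem \ref{thm:main} is local: it says nothing about conformal classes far from that of $g_0$, and we do not prove that $g$ is unique. It rests on two estimates, which we state next.

\numberwithin{equation}{section}
\section{Two estimates for the Margulis function}\label{sec:results}

Scale $g_0$ so that its sectional curvature is at most $-1$. All $C^j$ and Sobolev norms are defined using $g_0$. We look for $g$ in the form
\[
g=(1+2u)g_1,\qquad u\in C^\infty(M,\R).
\]
The connection $\nabla$, the divergence, the pointwise norms, the $L^2$ product $\langle\cdot,\cdot\rangle$ and the means of functions refer to $g_1$, and $D=\nabla^*\nabla$ is the nonnegative Laplacian of $g_1$. Distances and the entropy $h$ refer to $g$. The pair $(g_1,u)$ is called \emph{admissible} if
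\[
\|g_1-g_0\|_{C^3}+\|u\|_{C^3}\leqslant\varepsilon_0,
\]
where $\varepsilon_0>0$ depends only on $g_0$ and is fixed in \S\ref{sec:averaging}.

Fix $o\in\Mt$. For $\xi\in\partial\Mt$ let $b_\xi(x)=\lim_{z\to\xi}(d(x,z)-d(o,z))$ be the Busemann function of $g$. The Patterson--Sullivan measures $(\mu_x)_{x\in\Mt}$ are the nonzero finite measures on $\partial\Mt$, unique up to a common factor, such that
\[
\gamma_*\mu_x=\mu_{\gamma x},\qquad \dd\mu_x(\xi)=e^{-hb_\xi(x)}\dd\mu_o(\xi).
\]
Write $|\mu_x|$ for the total mass. By the orbit counting theorem \cite{Mar}, \cite[Chapter 4]{Rob}, there is $\kappa>0$ such that
\begin{equation}\label{eq:count}
\#\{\gamma\ |\ d(x,\gamma y)\leqslant R\}\sim\frac\kappa h\,|\mu_x|\,|\mu_y|\,e^{hR}.
\end{equation}
Consequently
\begin{equation}\label{eq:residue}
\lim_{s\downarrow h}\,(s-h)\,\eta_g(s;x,y)=\kappa\,|\mu_x|\,|\mu_y|,
\end{equation}
and the convergence is dominated by the triangle inequality. Integrating in $y$ and comparing with \eqref{eq:margulis}, we see that $c_g(x)$ is a constant multiple of $|\mu_x|$. We normalize the measures so that
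\begin{equation}\label{eq:Phi}
\Phi_u(x)=|\mu_x|=\int_{\partial\Mt}e^{-hb_\xi(x)}\dd\mu_o(\xi)
\end{equation}
has mean $1$. If $\psi$ also has mean $1$, the equation to solve is $\Phi_u=\psi$.

The first estimate controls a weak norm of $u$. It comes from the resolvent.

\begin{theorem}\label{thm:low}
There are an integer $r\geqslant3$ and constants $\varepsilon_1\in(0,\varepsilon_0]$ and $C>0$ such that the following holds when $\|g_1-g_0\|_{C^r}+\|u\|_{C^r}\leqslant\varepsilon_1$. For each smooth $w$, the number $\langle w,\Phi_u\rangle$ depends continuously on $u$ in the $C^r$ topology. If $u$ has mean zero, then
\[
\langle u,\Phi_u\rangle\leqslant-C^{-1}\|u\|_{H^{-1/2}}^2+C\|u\|_{C^r}\bigl(\|g_1-g_0\|_{C^r}+\|u\|_{C^r}^2\bigr).
\]
\end{theorem}

The remainder here involves more derivatives than the main term controls. We do not try to recover them by an implicit function theorem. At a general metric the linearization averages over directions against $\mu_x$, which need not have a density, so there is no reason for it to be pseudo-differential. Instead we prove a nonlinear estimate at high frequency.

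\begin{theorem}\label{thm:high}
Let $k\geqslant4$ be an integer and $R>0$. There is $C>0$ such that every admissible pair with $\|g_1\|_{C^{2k}}+\|u\|_{C^{\lfloor k/2\rfloor+1}}\leqslant R$ satisfies
\[
\langle D^ku,\Phi_u\rangle\leqslant C-C^{-1}\|u\|_{H^{k-1}}^2 .
\]
\end{theorem}

The constant $\varepsilon_0$ does not depend on $k$, which is why the solutions will be smooth.

Three ideas in the proofs are borrowed from other subjects. Theorem \ref{thm:high} is obtained by pairing a differentiated Hamilton--Jacobi equation with a transported density, as in mean field games \cite{LL}. It uses a variant of the velocity averaging lemmas of kinetic theory \cite{GLPS}. The passage from coercive estimates to a solution follows Kato's method for equations with loss of derivatives \cite{Kato}.

The averaging lemma is proved in \S\ref{sec:averaging}, Theorem \ref{thm:high} in \S\ref{sec:high} and Theorem \ref{thm:low} in \S\ref{sec:low}. We deduce Theorem \ref{thm:main} in \S\ref{sec:main} and Corollary \ref{cor:yue} in \S\ref{sec:examples}.

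\section{Averaging for Patterson--Sullivan measures}\label{sec:averaging}

By a \emph{leafwise tensor} we mean a $\Gamma$-invariant family $T(x,\xi)$ of tensor fields on $\Mt$, indexed by $\xi\in\partial\Mt$, which is smooth in $x$ with all $x$-derivatives continuous in $(x,\xi)$. It lives on the compact space $\Gamma\backslash(\Mt\times\partial\Mt)\simeq SM$. All derivatives below are taken in $x$.

Let $v(x,\xi)$ be the $g$-unit vector at $x$ pointing to $\xi$. The graph of $v(\cdot,\xi)$ is a weak stable leaf of the geodesic flow, and $-v$ is the $g$-gradient of $b=b_\xi$. By the stable manifold theorem \cite{HPS},
\[
B_j=\nabla^jb\quad(j\geqslant1)\qquad\text{and}\qquad Y=\operatorname{grad}_{g_1}b=-(1+2u)v
\]
are leafwise tensors. The eikonal equation for $g$ reads
\begin{equation}\label{eq:eikonal}
\tfrac12|B_1|^2=\tfrac12+u .
\end{equation}

When $g=g_1=g_0$, the Hessian of $b$ is at least $1$ on $\ker\dd b$, and its trace is $h$. In general the $g$-Hessian of $b$ is given by the stable solution of the Riccati equation. As a function on the sphere bundle it depends continuously on $g$ in the $C^3$ topology, and so does $h$. We can therefore fix $\varepsilon_0$ so that, for all admissible pairs, the curvature of $g$ lies in a fixed compact subset of $(-\infty,-1/4]$, the tensors $B_1$ and $B_2$ are uniformly bounded, $|Y|\geqslant1/2$, and
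\begin{equation}\label{eq:adm}
B_2\geqslant\tfrac12\ \text{ on }\ker\dd b,\qquad \bigl|\dv Y-h|Y|^2\bigr|\leqslant1,\qquad \operatorname{tr}_g\operatorname{Hess}_gb\geqslant h-\tfrac14 .
\end{equation}
Also $|\dd\log\Phi_u|_g\leqslant h$ by \eqref{eq:Phi}, so $\Phi_u$ is uniformly bounded above and below. All constants in this section are uniform over admissible pairs.

Define a measure $m$ by
\[
\int f\,\dd m=\int_M\int_{\partial\Mt}f(x,\xi)\,\dd\mu_x(\xi)\,\dd\vol_{g_1}(x),
\]
and write $\|\cdot\|$ for the norm of $L^2(m)$. On tensors that do not depend on $\xi$ it is equivalent to the norm of $L^2(M)$. For every leafwise vector field $Z$,
\begin{equation}\label{eq:ibp}
\int\dv Z\,\dd m=h\int\dd b(Z)\,\dd m,
\end{equation}
because the difference is the integral over $M$ of the divergence of $x\mapsto\int Z\,\dd\mu_x$.

For Lebesgue measure on a sphere, a band of width $\delta$ around a great sphere has mass comparable to $\delta$. We need a weaker lower bound for $\mu_x$; any exponent smaller than $2$ would do.

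\begin{lemma}\label{lem:band}
There is $c>0$ such that, for all $x\in\Mt$, $\zeta\in T_x^*\Mt$ and $\delta\in(0,1]$,
\[
\mu_x\bigl\{\xi\ \big|\ |\zeta(Y(x,\xi))|\leqslant\delta|\zeta|\bigr\}\geqslant c\,\delta^{3/2}.
\]
\end{lemma}

\begin{proof}
It suffices to bound from below the mass of $E=\{\xi\ |\ |\zeta(v(x,\xi))|\leqslant\delta\}$ when $|\zeta|_g=1$. In this proof all geometric notions refer to $g$.

Let $O(y)$ be the set of endpoints of the rays from $x$ that meet the ball $B(y,R_0)$. Sullivan's shadow lemma \cite{Sul,Rob} gives $R_0,c>0$ such that
\[
\mu_x(O(y))\geqslant c\,e^{-h\,d(x,y)}.
\]
These constants are uniform. Indeed, the usual proof only needs a lower bound for the $\mu_y$-mass of the complement of a set of small visual diameter. That bound is obtained by moving the set off itself by one of finitely many elements of $\Gamma$. The elements can be chosen once for $g_0$, since our metrics are uniformly bi-Lipschitz to $g_0$ and uniformly pinched.

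Put $T=2\log(1/\delta)+T_0$. As the curvature is at most $-1/4$, we can fix $T_0\geqslant1$ so that every ball $B(y,R_0)$ with $d(x,y)=T$ is seen from $x$ within an angle $\delta/2$ of its center. Let
\[
\Sigma=\{\exp_x(Tv)\ |\ |v|=1,\ |\zeta(v)|\leqslant\delta/2\}.
\]
Then $O(y)\subset E$ for $y\in\Sigma$. By Riccati comparison, the mean curvature of a sphere is at least that of the tangent horosphere containing it. The last inequality in \eqref{eq:adm} thus gives
\[
\operatorname{area}(\Sigma)\geqslant c\,\delta\,e^{(h-1/4)T}.
\]
For fixed $\xi$, the points $y\in S(x,T)$ with $\xi\in O(y)$ lie in a ball of radius $2R_0$. They form a set of bounded area, since its outward collar of width $1$ has at least that volume and lies in a ball of radius $2R_0+1$. By Fubini's theorem,
\[
C\mu_x(E)\geqslant\int_\Sigma\mu_x(O(y))\,\dd y\geqslant c\,\delta\,e^{-T/4}\geqslant c'\delta^{3/2}.\qedhere
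\]
\end{proof}

\begin{lemma}\label{lem:averaging}
Let $f$ and $e$ be leafwise tensors of a fixed order, and let $w$ be a smooth tensor on $M$, with $\nabla_Yf=w+e$. For every $\tau>0$,
\[
\|w\|\leqslant\tau\|\nabla f\|+C_\tau\bigl(\|f\|+\|e\|\bigr).
\]
\end{lemma}

\begin{proof}
For small $\delta>0$ choose functions $\chi_i$ with $\sum\chi_i^2=1$ and $|\dd\chi_i|\leqslant C/\delta$, supported in balls $V_i$ of radius $\delta$ with bounded overlap. Lift $V_i$ to $\Mt$ and let $x_i$ be its center. We work with components in a chart from a fixed finite atlas. On $V_i$ the measures $\mu_x$ and $\mu_{x_i}$ are uniformly comparable. Moreover $|Y(x,\xi)-Y(x_i,\xi)|\leqslant C\delta$, because $B_2$ is bounded. Hence
\[
Y(x_i,\xi)\cdot\partial(\chi_if_\xi)=\chi_iw+e_{i,\xi},\qquad |e_{i,\xi}|\leqslant C\bigl(\delta|\nabla f|+\delta^{-1}|f|+|e|\bigr)\mathbf 1_{V_i}.
\]
Take Fourier transforms. If $|\zeta\cdot Y(x_i,\xi)|\leqslant\delta|\zeta|$, then
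\[
|\widehat{\chi_iw}(\zeta)|^2\leqslant2\delta^2|\zeta|^2\,|\widehat{\chi_if_\xi}(\zeta)|^2+2\,|\widehat{e_{i,\xi}}(\zeta)|^2.
\]
The left side does not depend on $\xi$. Integrate over these $\xi$ against $\mu_{x_i}$, using Lemma \ref{lem:band} on the left and extending the integral to all $\xi$ on the right. Then integrate in $\zeta$ and sum over $i$. By Plancherel's theorem,
\[
\delta^{3/2}\|w\|^2\leqslant C\bigl(\delta^2\|\nabla f\|^2+\delta^{-2}\|f\|^2+\|e\|^2\bigr).
\]
Choose $\delta$ so that $C\delta^{1/2}\leqslant\tau^2$.
\end{proof}

\section{Proof of the high frequency estimate}\label{sec:high}

We prove Theorem \ref{thm:high}. Constants may now depend on $k$ and $R$. Since $u$ is smooth, all the quantities below are finite. Put
\[
\beta_l=1+\sum_{1\leqslant j<l}|B_j|.
\]

\emph{Step 1: the differentiated eikonal equation.} Let $3\leqslant l\leqslant k$. Differentiate \eqref{eq:eikonal} $l$ times, and also $l-1$ times, and reorder the derivatives. This gives
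\begin{align}
\nabla_YB_l+\mathcal UB_l&=\nabla^lu+E_l,\label{eq:top}\\
\iota_Y^{(a)}B_l&=\nabla^{l-1}u+E_{l,a},\qquad1\leqslant a\leqslant l.\label{eq:slot}
\end{align}
Here $\iota_Y^{(a)}$ inserts $Y$ in the $a$-th slot. The operator $\mathcal U$ is the sum, over the $l$ slots, of the action of the symmetric endomorphism $B_2$ on that slot. The errors are sums of contractions of $B_i\otimes B_j$ with $i,j<l$ and $i+j\leqslant l+2$, possibly multiplied by a covariant derivative of the curvature of $g_1$. So they are $O(\beta_l)$ as soon as $B_j$ is bounded for $j\leqslant\lfloor l/2\rfloor+1$. Assume this for the moment.

Let $P$ be the orthogonal projection onto $Y^\perp=\ker\dd b$, applied in every slot. By \eqref{eq:adm} we have $(\mathcal UPB_l)\cdot PB_l\geqslant\frac l2|PB_l|^2$. By \eqref{eq:slot},
\[
|(1-P)B_l|\leqslant C\bigl(|\nabla^{l-1}u|+\beta_l\bigr).
\]
Taking the pointwise product of \eqref{eq:top} with $B_l$, we obtain
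\begin{equation}\label{eq:pointwise}
\tfrac12Y|B_l|^2+\tfrac l2|B_l|^2\leqslant\nabla^lu\cdot B_l+C|B_l|\bigl(|\nabla^{l-1}u|+\beta_l\bigr).
\end{equation}

\emph{Step 2: uniform bounds on low derivatives.} We claim that
\begin{equation}\label{eq:sup}
|B_l|\leqslant C,\qquad1\leqslant l\leqslant\lfloor k/2\rfloor+1 .
\end{equation}
This is known for $l\leqslant2$. Let $3\leqslant l\leqslant\lfloor k/2\rfloor+1$, and suppose that $B_j$ is bounded for $j<l$. Then \eqref{eq:pointwise} holds with $\beta_l\leqslant C$. At a maximum of $|B_l|$ on the compact space $SM$ its first term vanishes, so $|B_l|\leqslant C(1+\|u\|_{C^l})$. This proves \eqref{eq:sup}. In particular Step 1 applies with $l=k$.

\emph{Step 3: the energy inequality.} Set
\[
A=\|B_k\|,\qquad L=\|\beta_k\|,\qquad U=\|\nabla^{k-1}u\|.
\]
Note that $L$ is bounded from below. By \eqref{eq:ibp} and \eqref{eq:adm},
\[
\int Y|B_k|^2\,\dd m=-\int|B_k|^2\bigl(\dv Y-h|Y|^2\bigr)\dd m\geqslant-A^2 .
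\]
Integrating \eqref{eq:pointwise} with $l=k\geqslant4$ therefore gives
\begin{equation}\label{eq:energy}
A^2\leqslant\int\nabla^ku\cdot B_k\,\dd m+CA(U+L).
\end{equation}

The integral on the right only involves the average of $B_k$ over $\xi$, which is determined to leading order by $\Phi_u$. Indeed, differentiating \eqref{eq:Phi} gives
\[
\nabla^k\Phi_u=\int_{\partial\Mt}(-hB_k+T)\,\dd\mu_x,
\]
where $T$ is a sum of products of at least two tensors $B_j$ whose orders add up to $k$. In each monomial of $T$ or $\nabla T$, all factors but one are bounded by \eqref{eq:sup}. Hence $|T|\leqslant C\beta_k$ and $|\nabla T|\leqslant C(|B_k|+\beta_k)$. One integration by parts, using \eqref{eq:ibp}, gives
\[
\Bigl|\int\nabla^ku\cdot T\,\dd m\Bigr|\leqslant CU(A+L).
\]
In the same way $\|\Phi_u\|_{H^{k-1}}\leqslant CL$. Also $\|u\|_{H^{k-1}}\leqslant C(U+1)$, since $u$ is bounded. The operator $(\nabla^*)^k\nabla^k-D^k$ has order at most $2k-2$, so
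\[
\bigl|\langle\nabla^ku,\nabla^k\Phi_u\rangle-\langle D^ku,\Phi_u\rangle\bigr|\leqslant C(U+1)L .
\]
Inserting these bounds in \eqref{eq:energy}, we find
\begin{equation}\label{eq:energy2}
A^2+h^{-1}\langle D^ku,\Phi_u\rangle\leqslant C(A+L)(U+L).
\end{equation}

\emph{Step 4: absorption.} For $j\geqslant2$, formula \eqref{eq:ibp} gives
\[
\|B_j\|^2\leqslant C\|B_{j-1}\|\bigl(\|B_{j+1}\|+\|B_j\|\bigr).
\]
Since $B_1$ is bounded, induction on $j$ shows that $L\leqslant\tau A+C_\tau$ for every $\tau>0$.

Next, \eqref{eq:slot} with $l=k$ and $a=1$ reads $\nabla_YB_{k-1}=\nabla^{k-1}u+O(\beta_k)$. Lemma \ref{lem:averaging} gives $U\leqslant\tau A+C_\tau L$. Together, these two bounds show that
\[
U+L\leqslant\tau A+C_\tau\qquad\text{for every }\tau>0.
\]
The right side of \eqref{eq:energy2} is thus at most $\frac12A^2+C$. Finally $\|u\|_{H^{k-1}}\leqslant C(A+1)$, and Theorem \ref{thm:high} follows.\qed

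\section{Application of the resolvent}\label{sec:low}

We now prove Theorem \ref{thm:low}. Passing to the orientation cover if necessary, we assume that $M$ is oriented. Let $\Omega$ be the volume form of $g_0$ and $h_0$ its entropy. By rescaling vectors, we identify the unit tangent bundle of any metric $g$ with that of $g_0$, denoted by $\pi:SM\to M$. Let $X_g$ be the geodesic vector field of $g$ and $\varphi_t$ its flow. For $\Re s$ large, put
\[
\mathrm R_g(s)=(s-\mathcal L_{X_g})^{-1}=\int_0^\infty e^{-ts}\varphi_t^*\,\dd t,
\]
acting on $(n-1)$-forms on $SM$. For $w\in C^\infty(M)$, set
\[
P_g(s;w)=\int_{M\times M}w(x)\,\eta_g(s;x,y)\,\Omega(x)\,\Omega(y).
\]

The next lemma is the formula of \cite{DR} and \cite[\S1]{CGB} for the currents of integration on two fibers of $\pi$, averaged over both fibers. The averaged currents are smooth, which allows a direct proof.

\begin{lemma}\label{lem:pairing}
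For $\Re s$ large, and with a sign that does not depend on $g$,
\[
P_g(s;w)=\pm\int_{SM}\pi^*(w\Omega)\wedge\mathrm R_g(s)\,\iota_{X_g}\pi^*\Omega .
\]
\end{lemma}

\begin{proof}
There are no conjugate points, so $(t,v)\mapsto(\pi v,\pi\varphi_tv)$ is a local diffeomorphism from the connected manifold $(0,\infty)\times SM$ to $M\times M$. Its fiber over $(x,y)$ is the set of geodesic arcs of positive length from $x$ to $y$. It pulls $w(x)\Omega(x)\wedge\Omega(y)$ back to
\[
\pm\,\dd t\wedge\pi^*(w\Omega)\wedge\varphi_t^*\iota_{X_g}\pi^*\Omega .
\]
Multiply by $e^{-ts}$ and integrate. The sign is locally constant in $g$.
\end{proof}

We use three published results.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item\label{it:simple} The resolvent $\mathrm R_g(s)$ continues meromorphically to $\mathbb C$. Its poles are called resonances, and $h_0$ is a resonance of multiplicity one for $g_0$. See \cite{GLP} and \cite{Hum}: on forms annihilated by $\iota_X$, the entropy is a simple resonance in degree $n-1$ and is not a resonance in degree $n-2$.

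\item\label{it:perturb} There are anisotropic Sobolev spaces $\mathcal H^2\subset\mathcal H^1\subset\mathcal H^0$ of currents, independent of $g$ and lying between two ordinary Sobolev spaces, with the following properties. First order differential operators map $\mathcal H^{i+1}$ to $\mathcal H^i$, with norm controlled by finitely many derivatives of their coefficients. On each compact subset of $\{\Re s>0\}$ free of resonances of $g_0$, the operators $\mathrm R_g(s)$ are uniformly bounded on each $\mathcal H^i$, for $g$ in a $C^\infty$ neighborhood of $g_0$. Resonances, counted with multiplicity, depend continuously on $g$. See \cite{GB} and \cite[\S4.1]{CDKP}.

\item\label{it:normal} For the flow of $g_0$ and a real smooth $w$ with $\int w\,\Omega=0$, the correlation
\[
\mathcal C_w(t)=\frac1{\vol\mathbb S^{n-1}}\int_M\int_{S_xM}w(x)\,w(\pi\varphi_tv)\,\dd v\,\Omega(x)
\]
decays exponentially \cite{Liv}, and
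\begin{equation}\label{eq:coercive}
\int_0^\infty\mathcal C_w(t)\,\dd t\geqslant c\,\|w\|_{H^{-1/2}}^2 .
\end{equation}
Up to a positive factor, the left side is the quadratic form of Guillarmou's operator $\Pi_0$. Using the wavefront set of the resolvent, he shows that $\Pi_0$ is an elliptic pseudo-differential operator of order $-1$. It is nonnegative, and injective on functions of mean zero, which gives \eqref{eq:coercive}. See \cite{Gui} and \cite[\S2]{GKL}.
\end{enumerate}

Let $\mathscr C$ be a small circle around $h_0$ such that the closed disc it bounds contains no other resonance of $g_0$. A $C^\infty$ neighborhood contains all smooth metrics in some $C^r$ ball. So we can fix $r\geqslant3$ such that \ref{it:perturb} applies on $\mathscr C$ when $\|g-g_0\|_{C^r}$ is small. There is then exactly one resonance inside $\mathscr C$, and it is simple. It is the entropy $h$ of $g$, which is close to $h_0$ and is a pole of $P_g(s;1)$ by \eqref{eq:residue}. Therefore
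\begin{equation}\label{eq:F}
F(g;w):=\frac1{2\pi i}\int_{\mathscr C}P_g(s;w)\,\dd s=\int_Mw\,q_g\,\Omega,
\end{equation}
where $q_g(x)=\kappa|\mu_x|\int_M|\mu_y|\,\Omega(y)$ is a positive multiple of $c_g(x)$.

\begin{lemma}\label{lem:taylor}
After increasing $r$, the map $g\mapsto F(g;w)$ is continuous in the $C^r$ topology near $g_0$, and
\[
F(g;w)=F(g_0;w)+F'(g-g_0;w)+O\bigl(\|g-g_0\|_{C^r}^2\|w\|_{C^r}\bigr),
\]
where $F'$ is bilinear and $|F'(S;w)|\leqslant C\|S\|_{C^r}\|w\|_{C^r}$. If $w$ is real and $\int w\,\Omega=0$, then $F(g_0;w)=0$ and
\[
F'(2wg_0;w)\leqslant-c\,\|w\|_{H^{-1/2}}^2 .
\]
\end{lemma}

\begin{proof}
The field $X_g$ is a smooth function of the $1$-jet of $g$. Put $Z=X_g-X_{g_0}$ and $\mathrm R_0=\mathrm R_{g_0}(s)$. As operators from $\mathcal H^2$ to $\mathcal H^0$,
\[
\mathrm R_g(s)=\mathrm R_0+\mathrm R_0\mathcal L_Z\mathrm R_0+\mathrm R_g(s)\mathcal L_Z\mathrm R_0\mathcal L_Z\mathrm R_0 .
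\]
By Lemma \ref{lem:pairing} and \ref{it:perturb}, this gives an expansion of $P_g(s;w)$ with a quadratic remainder, uniformly on $\mathscr C$. Its linear term $P'(s)$ is meromorphic in $\Re s>0$, with poles only at resonances of $g_0$. Integrating over $\mathscr C$ gives the expansion of $F$. Continuity follows from the identity $\mathrm R_g-\mathrm R_{g'}=\mathrm R_g\mathcal L_{X_g-X_{g'}}\mathrm R_{g'}$.

Suppose now that $\int w\,\Omega=0$. Then $F(g_0;w)=0$ because $q_{g_0}$ is constant. We compute $P'(s)$ for the variation $(1+2\tau w)g_0$ in the region where the series converges. The derivative of $d(x,y)$ at $\tau=0$ is the integral of $w$ along the geodesic from $x$ to $y$. In polar coordinates around $x$, the volume density of the symmetric space does not depend on the direction. Writing $\mathcal A(\rho)$ for the area of its sphere of radius $\rho$, we get, for $\Re s$ large,
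\[
P'(s)=-s\int_0^\infty e^{-s\rho}\mathcal A(\rho)\int_0^\rho\mathcal C_w(t)\,\dd t\,\dd\rho .
\]
We have $\mathcal A(\rho)=a_0e^{h_0\rho}(1+O(e^{-\rho}))$ with $a_0>0$, and $\mathcal C_w$ decays exponentially. So this expression continues meromorphically past $\Re s=h_0$, with residue
\[
F'(2wg_0;w)=-h_0a_0\int_0^\infty\mathcal C_w(t)\,\dd t
\]
at $h_0$. We conclude by \eqref{eq:coercive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
Let $J=\dd\vol_{g_1}/\Omega$, $\varepsilon=\|g_1-g_0\|_{C^r}$ and $a=\|u\|_{C^r}$. By \eqref{eq:F},
\[
\langle w,\Phi_u\rangle=\vol_{g_1}(M)\,\frac{F(g;Jw)}{F(g;J)} .
\]
For small $\varepsilon_1$ the denominator is bounded above and below by positive constants. The continuity statement follows from Lemma \ref{lem:taylor}.

If $u$ has mean zero, then $w=Ju$ satisfies $\int w\,\Omega=0$. Moreover $\|J-1\|_{C^r}\leqslant C\varepsilon$, so $g-g_0=2wg_0+S$ with $\|S\|_{C^r}\leqslant C\varepsilon$. Lemma \ref{lem:taylor} gives
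\[
F(g;w)\leqslant-c\,\|w\|_{H^{-1/2}}^2+Ca(\varepsilon+a^2).
\]
Since $\|u\|_{H^{-1/2}}\leqslant C\|w\|_{H^{-1/2}}$, this is the required estimate.
\end{proof}

\section{Conformal classes near a symmetric metric}\label{sec:main}

In this section we prove Theorem \ref{thm:main}. We may assume that $\psi$ has mean $1$. With $r$ as in Theorem \ref{thm:low}, put
\[
k=4(r+n)+4,\qquad\ell=\tfrac k2+1,\qquad K=2k,\qquad\varepsilon=\|g_1-g_0\|_{C^K}+\|\psi-1\|_{C^K}.
\]
Note that $\ell\geqslant r$ and $\ell+n<k-1$. We consider smooth functions $u$ of mean zero such that
\begin{equation}\label{eq:sign}
\langle D^ju,\Phi_u-\psi\rangle\geqslant0\qquad\text{for all }j\geqslant0 .
\end{equation}

\begin{lemma}\label{lem:apriori}
There are $\rho\in(0,\varepsilon_1/2]$ and $\theta,C>0$, independent of $g_1$ and $\psi$, with the following property. Suppose that $\varepsilon\leqslant\varepsilon_1/2$, that $\|u\|_{C^\ell}\leqslant\rho$, and that \eqref{eq:sign} holds. Then
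\[
\|u\|_{C^\ell}\leqslant C\varepsilon^\theta .
\]
Moreover each norm $\|u\|_{H^j}$ is bounded in terms of finitely many derivatives of $g_1$ and $\psi$.
\end{lemma}

\begin{proof}
By \eqref{eq:sign}, $\langle D^ku,\Phi_u\rangle\geqslant\langle u,D^k\psi\rangle\geqslant-C$. Theorem \ref{thm:high} gives
\begin{equation}\label{eq:Hk}
\|u\|_{H^{k-1}}\leqslant C,
\end{equation}
with $C$ independent of $\rho\leqslant\varepsilon_1/2$.

Put $a=\|u\|_{C^r}\leqslant\rho$. The case $j=0$ of \eqref{eq:sign} gives $\langle u,\Phi_u\rangle\geqslant\langle u,\psi-1\rangle\geqslant-C\varepsilon a$. By Theorem \ref{thm:low},
\[
\|u\|_{H^{-1/2}}^2\leqslant Ca(\varepsilon+a^2).
\]
On the other hand, Sobolev embedding, interpolation and \eqref{eq:Hk} give
\[
a\leqslant C\|u\|_{H^{r+n}}\leqslant C\|u\|_{H^{-1/2}}^{3/4}\|u\|_{H^{k-1}}^{1/4}\leqslant C\|u\|_{H^{-1/2}}^{3/4}.
\]
Hence $a^{5/3}\leqslant C_1(\varepsilon+a^2)$. Fix $\rho$ with $C_1\rho^{1/3}\leqslant1/2$. Then $a\leqslant C\varepsilon^{3/5}$. Since $\ell+n<k-1$, interpolating between this bound and \eqref{eq:Hk} proves the first assertion.

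For the second, suppose that $u$ is bounded in $H^{j-1}$ for some $j\geqslant k$. Then it is bounded in $C^{j-1-n}$, and $j-1-n\geqslant\lfloor(j+1)/2\rfloor+1$. Theorem \ref{thm:high} with $j+1$ in place of $k$, together with \eqref{eq:sign}, bounds $u$ in $H^j$. We conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\varepsilon_*$ so small that $\varepsilon\leqslant\varepsilon_1/2$ and $C\varepsilon^\theta<\rho$ in Lemma \ref{lem:apriori}. Let $E_N$ be the real span of the eigenfunctions of $D$ with eigenvalue in $(0,N]$, and let $Q_N$ be the orthogonal projection onto $E_N$. On the compact convex set
\[
\mathcal K_N=\{u\in E_N\ |\ \|u\|_{C^\ell}\leqslant\rho\}
\]
the map $G(u)=Q_N(\Phi_u-\psi)$ is continuous, by Theorem \ref{thm:low}.

We claim that $G$ has a zero. Otherwise Brouwer's theorem gives a fixed point $u\in\mathcal K_N$ of the map $u\mapsto\rho\,G(u)/\|G(u)\|_{C^\ell}$. Then $\|u\|_{C^\ell}=\rho$ and $G(u)=\sigma u$ for some $\sigma>0$. Since $D$ preserves $E_N$,
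\[
\langle D^ju,\Phi_u-\psi\rangle=\sigma\langle D^ju,u\rangle\geqslant0,\qquad j\geqslant0 .
\]
Lemma \ref{lem:apriori} gives $\|u\|_{C^\ell}<\rho$, a contradiction.

Let $u_N\in\mathcal K_N$ be a zero of $G$. It satisfies \eqref{eq:sign} with equality. By Lemma \ref{lem:apriori}, the sequence $(u_N)$ is bounded in every Sobolev space, so a subsequence converges in $C^\infty$ to some $u$. By the continuity statement in Theorem \ref{thm:low}, $\Phi_u-\psi$ is orthogonal to every nonconstant eigenfunction of $D$. It also has mean zero, so $\Phi_u=\psi$.

The metric $g=(1+2u)g_1$ is smooth. It is negatively curved because $(g_1,u)$ is admissible, and $c_g$ is a constant multiple of $\psi$. Finally, if $(g_1,\psi)\to(g_0,1)$ in $C^\infty$, then $u$ stays bounded in every $H^j$ and tends to $0$ in $C^\ell$. By interpolation it tends to $0$ in $C^\infty$.
\end{proof}

\section{Examples of metrics with constant Margulis function}\label{sec:examples}

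It remains to find conformal classes to which Theorem \ref{thm:main} applies and which contain no locally symmetric metric of negative curvature.

\begin{proposition}\label{prop:classes}
Let $n\geqslant3$. There is a $C^\infty$-dense set of metrics $g_1$ on $M$ which are not conformal to any negatively curved locally symmetric metric.
\end{proposition}

\begin{proof}
By Mostow rigidity \cite{Mos}, every such locally symmetric metric on $M$ is isometric to a constant multiple of $g_0$. It suffices to arrange that $(M,g_1)$ is not conformally diffeomorphic to $(M,g_0)$.

If $n=3$, then $g_0$ has constant curvature and is conformally flat. An arbitrarily small perturbation of any metric has nonzero Cotton tensor at some point.

Let $n\geqslant4$. Since $g_0$ is locally homogeneous, its Weyl tensors, read in conformal frames, form a single orbit of the linear conformal group. This orbit has dimension at most $1+n(n-1)/2$. The space of algebraic Weyl tensors has the larger dimension $n(n+1)(n+2)(n-3)/12$, so the orbit has empty interior. Given any metric, add to it a tensor $\chi(x)W_{ikjl}x^kx^l\,\dd x^i\dd x^j$ in normal coordinates, where $\chi$ is a cutoff and $W$ is a small algebraic Weyl tensor. This changes the Weyl tensor at the origin by a fixed nonzero multiple of $W$. We can therefore move it off the orbit.
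\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:yue}]
Apply Theorem \ref{thm:main} with $\psi=1$ to a sequence of metrics $g_1\to g_0$ given by Proposition \ref{prop:classes}. Closed hyperbolic manifolds exist in every dimension, so \eqref{eq:yue} fails for every $n\geqslant3$.
\end{proof}

In these examples the measures $\mu_x$ are all probability measures, and \eqref{eq:count} gives the counting statement of the introduction. Differentiating \eqref{eq:Phi} once and twice shows that, at every point $x$,
\[
\int_{\partial\Mt}v(x,\xi)\,\dd\mu_x(\xi)=0,\qquad\int_{\partial\Mt}\operatorname{tr}_g\operatorname{Hess}_gb_\xi(x)\,\dd\mu_x(\xi)=h .
\]
Thus the horospheres through each point have mean curvature $h$ on average. If all of them had mean curvature $h$, the metric would be locally symmetric, by the results of \cite{FL}, \cite{BFL} and \cite{BCG}. Corollary \ref{cor:yue} shows that this rigidity theorem has no averaged version in dimension $n\geqslant3$.

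\end{document}
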